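\documentclass[english]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ovl}[1]{\overline{#1}}
\newcommand{\ra}{\rightarrow}

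\title[Nonadmissible irreducible representations]{On nonadmissible smooth irreducible representations of reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bG$ be a connected reductive group over a nonarchimedean local field $F$ of residue characteristic $p$, and let $k$ be a field of characteristic $p$.
We show that all smooth irreducible $k$-representations of $\bG(F)$ are admissible if and only if every isotropic simple factor of $\bG^{\ad}$ is $\PGL_2$ over $\Q_p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a nonarchimedean local field of residue characteristic $p$, and let $G$ be the group of $F$-points of a connected reductive group $\bG$.
A representation of $G$ is \emph{smooth} if its vectors have open stabilizers, and \emph{admissible} if in addition each open subgroup fixes only a finite-dimensional subspace.
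When the coefficients have characteristic other than $p$, irreducibility forces admissibility \cite[II.2.8]{V}.
In characteristic $p$, admissibility is a hypothesis of the classification in \cite{AHHV}, and \cite[Question 1]{AHHV2} asks whether it is automatic.

It is automatic for $\GL_2(\Q_p)$ by \cite{BL,Br03,Berger}.
Le \cite{Le} found the first counterexamples, for $\GL_2(\Q_{p^3})$ with $p>2$.
Ghate and Sheth \cite{GS} treated $\GL_2(\Q_{p^2})$, and Ghate, Le, and Sheth \cite{GLS} treated $\GL_n(F)$ when $p>3$ and the residue field is larger than $\F_p$.
Recently Huang \cite{Huang} treated $\GL_2(F)$ for $p\geq 5$ and $F\neq\Q_p$ totally ramified, and Le and Singh \cite{LS} treated $\GL_n(F)$ for $p>7$ and all $F\neq \Q_p$.
All of these examples come from diagrams for $\GL_2(F)$ and parabolic induction, so they do not reach $\GL_n(\Q_p)$.
We answer the question for every group, every prime, and every coefficient field.

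\begin{thm}\label{thm:main}
Let $k$ be a field of characteristic $p$.
There is a nonadmissible smooth irreducible $G$-representation over $k$ if and only if $\bG^{\ad}$ has an isotropic $F$-simple factor $\bH$ with $(F,\bH)\neq(\Q_p,\PGL_2)$.
\end{thm}

\noindent
Thus $\GL_2(\Q_p)$ is the only exception among the groups $\GL_n(F)$ with $n\geq 2$.
If $k$ is uncountable and algebraically closed, Schur's lemma holds and our examples are absolutely irreducible.
For most groups we can also obtain absolute irreducibility over a finite field, as in \cite{Le}.

\begin{thm}\label{thm:abs}
Suppose that $\bG^{\ad}$ has an isotropic $F$-simple factor, which is not split if $F=\Q_p$.
Then $G$ has a nonadmissible smooth absolutely irreducible representation over a finite field.
For $G=\GL_2(F)$, this field can be taken to be the residue field of $F$.
\end{thm}

\noindent
We do not prove this refinement for split groups over $\Q_p$.
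Nor do we prescribe socles or general endomorphism algebras, as is done in the cases covered by \cite{LS}.

Here is an outline of the construction, which uses no diagrams.
We look for a compactly induced representation $C$ having $C\oplus C$ as a subquotient.
A formal argument then gives a nonzero finitely generated $\Pi$ with $\Pi\cong\Pi\oplus\Pi$, and no irreducible quotient of such a $\Pi$ is admissible.
The subquotients of $C$ are detected by the cohomology of a compact unipotent subgroup and are recorded in a finite directed graph.
A count of cohomology classes shows that the graph contains two interlocking cycles.
The count is needed only in rank one and for the split groups of types $A_2$, $B_2$, and $G_2$ over $\Q_p$.

Several ingredients have precedents.
The use of two cycles is the idea behind \cite{Le,GLS}.
Our cohomology functors are localizations of ones studied by Emerton \cite{Emerton}, Hauseux \cite{Hauseux}, and Heyer \cite{Heyer}.
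Schraen \cite{Schraen} and Wu \cite{Wu} used such cohomology to study the universal supersingular representations of $\GL_2(F)$.
For $\GL_n$ with $n\geq 3$, Feng, Lee, Li, McDonald, and Reddy \cite{FLLMR} showed that certain universal supersingular representations, which are of infinite length, are nonadmissible.
They did so by finding families of principal series among the subquotients.

\subsection{Notation}
All representations are smooth.
Unless we say otherwise, $k$ is a finite field of characteristic $p$.
We write $\ind$ for compact induction.

Let $S$ be a maximal split torus with centralizer $Z$ and Weyl group $W$, and let $B=ZU$ and $\ovl B=Z\ovl U$ be opposite minimal parabolic subgroups.
Let $K$ be the stabilizer of a special point of the apartment of $S$ in the enlarged building.
Let $K^\circ\subset K$ be the parahoric subgroup and $K_1$ its pro-$p$ radical.
For $H\subset G$, put $H_0=H\cap K$ and $H_1=H\cap K_1$.
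We use the following standard facts (see \cite{BT,HV}).
We have $G=UZK=\ovl UZK$, $K=Z_0K^\circ$, and $U_0K_1=U_0Z_1\ovl U_1$.
The group $Z/Z_0$ is free abelian.
The group $K^\circ/K_1$ is a finite reductive group with Weyl group $W$, in which $U_0$ and $\ovl U_0$ map onto the unipotent radicals of opposite Borel subgroups.

Let $\Lambda\subset S$ be the group of values of cocharacters at a fixed uniformizer.
It is central in $Z$ and has finite index in $Z/Z_0$.
Let $Z^+=\{z\in Z: zU_0z^{-1}\subset U_0\}$ and $\Lambda^+=\Lambda\cap Z^+$, and fix $\lambda_0\in\Lambda^+$ strictly contracting $U$.
Let $\cK$ be the fraction field of $k[\Lambda]$.
For $w\in W$, put $U(w)=U_0\cap w^{-1}\ovl Uw$.
When $\bG$ is split over $\Q_p$, we take $K=\bG(\Z_p)$ and write $T$ for $Z$.

\section{Lattices}\label{sec:lat}

\subsection{Localized cohomology}

Let $\cE$ be the category of smooth $\cK[Z]$-modules on which $\Lambda\subset Z$ acts through $\Lambda\subset\cK^\times$.
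Its objects are unions of objects of finite length.
We call the simple objects \emph{exponents}.
For a $Z_0$-representation $V$ over $k$, put
\[
V^\natural=\cK\otimes_{k[\Lambda]}\ind_{Z_0}^ZV\in\cE .
\]

\begin{lemma}\label{lemma:simple}
The exponents are the $V^\natural$ with $V$ irreducible.
In particular, they are finite in number.
\end{lemma}
\begin{proof}
Every exponent is a quotient of such a $V^\natural$, so it suffices to show that $V^\natural$ is simple.
The representation $\ind_{Z_0}^ZV=\oplus_{z\in Z/Z_0}zV$ is $Z_0$-semisimple.
A nonzero $Z$-subrepresentation therefore contains a copy of $V$, and hence the image of a nonzero endomorphism.
For a total order on $Z/Z_0$, the leading term of this endomorphism is an isomorphism $V\ra zV$.
So the endomorphism is injective, and it becomes bijective on the finite-dimensional space $V^\natural$.
\end{proof}

For a $B$-representation $\pi$, the monoid $Z^+$ acts on $H^i(U_0,\pi)$ by the \emph{Hecke action} $z\cdot c=\mathrm{cor}_{zU_0z^{-1}}^{U_0}(z_*c)$ of \cite{Emerton}.
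We set
\[
J^i(\pi)=\cK\otimes_{k[\Lambda^+]}H^i(U_0,\pi)\in\cE .
\]
The $J^i$ form a $\delta$-functor which commutes with filtered colimits.
The same definition applies to smooth $U_0Z^+$-modules.
If $\lambda_0$ is locally nilpotent on such a module, then it is locally nilpotent on its cohomology, since a continuous cochain takes finitely many values.

\begin{prop}\label{prop:ind}
Let $X$ be a finite-dimensional $K$-representation.
Then $J^i(\ind_K^GX)=H^i(U_0,X)^\natural$, and every nonzero subrepresentation $A$ of $\ind_K^GX$ has $J^0(A)\neq0$.
\end{prop}
\begin{proof}
The subspace $Y=\oplus_{z\in Z^+/Z_0}k[U_0]z\otimes X$ of $k[G]\otimes_{k[K]}X$ is stable under $U_0Z^+$.
Since $G=UZK$, every vector is moved into $Y$ by a power of $\lambda_0$.
So $Y$ has the same $J^i$ as $\ind_K^GX$.
By Shapiro's lemma, $z\otimes c\mapsto z\cdot c$ is an isomorphism from $k[Z^+]\otimes_{k[Z_0]}H^i(U_0,X)$ to $H^i(U_0,Y)$.
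This gives the first claim.
For the second, $A\cap Y$ is nonzero, so it has nonzero $U_0$-invariants, and $Y^{U_0}$ is torsion-free over $k[\Lambda^+]$.
\end{proof}

For a $Z$-representation $E$, let $I(E)=\Ind_{\ovl B}^GE$, \emph{viewed as a representation over $k$}.
For $e\in E$, let $f_e\in I(E)$ be supported on $\ovl BU_0$ with constant value $e$ on $U_0$.
One has $z\cdot f_e=f_{ze}$ for $z\in Z^+$.
If $\bG$ is split over $\Q_p$, we identify exponents with characters of $T(\F_p)$.
The next result is a variant of computations in \cite[\S 3]{Hauseux}.

\begin{prop}\label{prop:ps}
\leavevmode
\begin{enumerate}
\item If $f\in I(E)^{U_0}$, then $\lambda_0^n\cdot f$ is of the form $f_e$ for large $n$.
In particular, $J^0(I(E))=E$ for $E\in\cE$.
\item If $U$ corresponds to a root system of rank one and $U\not\cong\Q_p$, then $J^1(I(E))=0$.
\item If $\bG$ is split over $\Q_p$ and $\chi$ is an exponent, then $\dim_\cK J^i(I(\chi))$ is the number of $w\in W$ of length $i$.
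The composition factors of $J^1(I(\chi))$ are the $\chi^{s_\alpha}\alpha^{-1}$ with $\alpha$ simple.
\end{enumerate}
\end{prop}
\begin{proof}
The Bruhat filtration of $I(E)|_B$ has graded pieces $I_w$, consisting of functions on $\ovl BwU$ with compact support modulo $\ovl B$.
Let $I_w^+\subset I_w$ consist of those supported on $\ovl BwU_0$.
It is $U_0Z^+$-stable, and $\lambda_0$ is locally nilpotent on $I_w/I_w^+$.
Shapiro's lemma gives
\[
H^i(U_0,I_w^+)\cong E^w\otimes_k H^i(U(w),k).
\]
This respects the Hecke actions: in the double coset formula for restriction after corestriction, only the trivial double coset survives evaluation at $w$.
For $w=1$ we obtain the $f_e$, in degree $0$ only.
For $w\neq1$, the action of $\lambda_0$ on $H^0(U(w),k)$ is nilpotent.
This proves (1).

Suppose that $F$ has characteristic $0$.
Then $U(w)$ is a Poincar\'e group, whose dimension $d$ is that of $U(w)$ over $\Q_p$ \cite[I.4.5]{Serre}.
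Corestriction on $H^i$ is dual to restriction on $H^{d-i}$.
So $\lambda_0$ is bijective on the line $H^d(U(w),k)$ and nilpotent in the other degrees.
This proves (2) in this case.
It also proves (3), since $I_w$ contributes only in degree $\ell(w)$ and the connecting maps, which raise the degree and do not raise the length, vanish.

Suppose finally that $F$ has characteristic $p$ in (2), so that $U(w)=U_0$ for $w\neq 1$.
The center of $U$ contains a nonzero $F$-vector space.
So for $\lambda$ a large power of $\lambda_0$ there is a central $y\in U_0$ of order $p$ outside $\lambda U_0\lambda^{-1}$.
Corestriction from $\lambda U_0\lambda^{-1}$ to $\lambda U_0\lambda^{-1}\times\langle y\rangle$ is zero, because restriction is surjective and the index is $p$.
\end{proof}

\subsection{Lattices in principal series}

Call a finite-dimensional representation $X$ of $K/K_1$ \emph{balanced} if $X$ and its dual are generated by their $U_0$-invariants.
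Representations that are semisimple over $K^\circ$ are balanced, and so are parabolic inductions of semisimple representations of finite Levi subgroups.
The following is modeled on the comparison of compact and parabolic induction in \cite{Herzig}.

\begin{prop}\label{prop:embed}
Let $X$ be balanced and let $V=X^{U_0}$.
Then $V\ra X_{\ovl U_0}$ is bijective.
The resulting map $\ind_K^GX\ra I(V^\natural)$ is injective and induces a bijection on $J^0$.
\end{prop}
\begin{proof}
We first work in $K/K_1$.
Let $a$ be a simple root, with root groups $U_{\pm a}$ and reflection $n_a$.
For $v\in V$, the sum $\sum_{u\in U_a}un_av$ lies in $V$, and its terms with $u\neq1$ lie in $k[U_{-a}]V$.
So $n_aV\subset k[U_{-a}]V$, and $k[U_{-a}]V$ is stable under the Levi subgroup attached to $a$.
Hence so is $k[\ovl U_0]V$.
As this holds for all $a$, we have $k[\ovl U_0]V=X$, and $V\ra X_{\ovl U_0}$ is surjective.
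The same argument for the dual of $X$ gives injectivity.

Frobenius reciprocity now gives a $K$-map $x\mapsto\phi_x$ from $X$ to $I(V^\natural)$, where $\phi_x(g)$ is the image of $gx$ in $V$ for $g\in K$.
For $v\in V$ and $\lambda$ a large power of $\lambda_0$, the class of $\phi_v$ in $J^0(I(V^\natural))=V^\natural$ is
\[
\lambda^{-1}(\lambda\cdot\phi_v)(1)=\sum_{u\in\lambda^{-1}U_0\lambda/U_0}\phi_v(u).
\]
The term $u=1$ is $v$.
If $u\notin U_0$ and $u\in\ovl UzK$, then $\phi_v(u)\in zV$, and the image of $z$ in $Z/Z_0$ is a nonzero element of a fixed convex cone containing no line (apply \cite[4.4.4]{BT} to $\lambda u$).
Thus the map on $J^0$ comes from an endomorphism of $\ind_{Z_0}^ZV$ whose lowest term is the identity.
It is therefore bijective.
The kernel of $\ind_K^GX\ra I(V^\natural)$ vanishes by Proposition \ref{prop:ind}.
\end{proof}

For an exponent $E$, an \emph{$E$-lattice} is a $G$-representation isomorphic to a nonzero finitely generated $k[G]$-submodule of $I(E)$.

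\begin{prop}\label{prop:extract}
Let $\pi$ be a $G$-representation and let $E\subset J^0(\pi)$ be an exponent.
Then $\pi$ contains an $E$-lattice $C\cong\ind_K^G\sigma$ with $J^0(C)=E$.
\end{prop}
\begin{proof}
Choose an irreducible $k[Z_0]$-submodule $V$ of $E$.
After multiplying $V$ by a suitable nonzero element of $k[\Lambda^+]$, we can lift it isomorphically to a $Z_0$-subrepresentation of $\pi^{U_0}$, which we also call $V$.
The normal pro-$p$ subgroup $Z_1$ acts trivially on $V$.
Let $\lambda$ be a large power of $\lambda_0$.
For $v\in V$, the vector $\lambda v$ is fixed by $\lambda U_0\lambda^{-1}Z_1\ovl U_0$.
So
\[
v'=\sum_{u\in U_1/\lambda U_0\lambda^{-1}}u\lambda v
\]
is fixed by $\ovl U_0K_1=U_1Z_1\ovl U_0$, and $\lambda\cdot v=\sum_{u\in U_0/U_1}uv'$.

We recall a result of Carter and Lusztig \cite[\S 7]{CL}.
In an $\ovl\F_p$-representation of $K^\circ/K_1$, the $U_0/U_1$-trace of an eigenvector for the opposite Borel subgroup is either zero or spans the $U_0$-invariants of an irreducible subrepresentation.
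Apply this to a basis of $V\otimes\ovl\F_p$ consisting of $Z\cap K^\circ$-eigenvectors.
We find that the $K$-representation $\sigma$ generated by $\lambda\cdot V$ is semisimple over $K^\circ$, with $\sigma^{U_0}=\lambda\cdot V\cong V$.
On $J^0$, the map $\ind_K^G\sigma\ra\pi$ induces a nonzero map $V^\natural\ra E$, which is an isomorphism by Lemma \ref{lemma:simple}.
So the map is injective by Proposition \ref{prop:ind}, and its image is an $E$-lattice by Proposition \ref{prop:embed}.
\end{proof}

For nonzero $e\in E$, let $C_e=k[G]f_e\subset I(E)$.
Since $\lambda\cdot f_e=\lambda f_e$ for $\lambda\in\Lambda^+$, this lattice is stable under the scalars $k[\Lambda^+]\subset\cK$.

\begin{prop}\label{prop:comm}
Let $E$ be an exponent and let $A\subset I(E)$ be a nonzero subrepresentation.
\begin{enumerate}
\item $J^0(A)=E$, and $A$ contains some $C_e$.
\item If $C\subset I(E)$ is finitely generated, then $hC\subset A$ for some nonzero $h\in k[\Lambda^+]$.
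Hence any $E$-lattice embeds in any other, and any two nonzero subrepresentations of a lattice intersect.
\item If $J^i(I(E))$ is finite-dimensional, then $J^i(A)\ra J^i(I(E))$ is surjective.
\end{enumerate}
\end{prop}
\begin{proof}
As $E$ is simple, $\cK C_e$ contains $f_{e'}$ for all $e'\in E$.
It then contains all functions supported on $\ovl BU$, and so it equals $I(E)$.
Thus $I(E)$ is the directed union of the $h^{-1}C_e$, with $h\in k[\Lambda^+]$ nonzero.
By Proposition \ref{prop:ps}(1), a subrepresentation with nonzero $J^0$ contains some $C_e$.
Proposition \ref{prop:extract} for $\pi=I(E)$ therefore shows that every finitely generated subrepresentation of $I(E)$ embeds in some $\ind_K^G\sigma$.
Now (1) follows from Proposition \ref{prop:ind}, and (2) follows from (1).

For (3), the image of $J^i(C_e)$ is stable under the automorphisms of $J^i(I(E))$ induced by the scalars $h$.
Being finite-dimensional, it is stable under their inverses.
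So it is everything.
\end{proof}

\section{Wild exponents}\label{sec:wild}

\subsection{A directed graph}

We say that an exponent $E$ is \emph{wild} if one, and hence every, $E$-lattice $C$ has a subquotient isomorphic to $C\oplus C$.
Draw an arrow $E\ra E'$ if $E'$ is a composition factor of $J^0(I(E)/A)$ for some nonzero subrepresentation $A$.
By Proposition \ref{prop:comm}(1),
\begin{equation}\label{eqn:ker}
J^0(I(E)/A)=\ker\big(J^1(A)\ra J^1(I(E))\big).
\end{equation}
Note also that in Proposition \ref{prop:extract}, $J^0(\pi)/E$ embeds in $J^0(\pi/C)$.

\begin{lemma}\label{lemma:peel}
Let $C\subset\pi$ be $G$-representations.
Let $D$ be a subobject of $J^0(\pi)$ with $D\cap J^0(C)=0$, and let $E$ be a composition factor of $D$.
Then some quotient of $\pi$ contains the direct sum of $C$ and an $E$-lattice.
\end{lemma}
\begin{proof}
We may assume that $D$ has finite length, and we induct on the length.
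Take a simple $E'\subset D$ and a lattice $C'\subset\pi$ with $J^0(C')=E'$.
Then $J^0(C\cap C')=0$, so $C\cap C'=0$ by Proposition \ref{prop:comm}(1).
If $E'\cong E$, we are done.
Otherwise replace $(\pi,D)$ by $(\pi/C',D/E')$.
\end{proof}

\begin{prop}\label{prop:branch}
Let $A\subset I(E)$ be nonzero.
Suppose that $J^0(I(E)/A)$ has two composition factors $E_1$ and $E_2$, counted with multiplicity, each joined to $E$ by a directed path of positive length.
Then $E$ is wild.
\end{prop}
\begin{proof}
If $E'\ra E''$, then every $E'$-lattice has a \emph{proper} quotient containing an $E''$-lattice.
This follows from Lemma \ref{lemma:peel} with $C=0$ and Proposition \ref{prop:comm}(2).
The same then holds along any path of positive length.

Order the two factors as they occur in a composition series, from the bottom.
Dividing successively by lattices, we obtain a quotient $\pi$ of $I(E)$ such that $E_1\subset J^0(\pi)$ and $E_2$ is a factor of $D=J^0(\pi)/E_1$.
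Choose a lattice $C'\subset\pi$ with $J^0(C')=E_1$, and a nonzero $C''\subset C'$ such that $C'/C''$ contains an $E$-lattice $C$.
Since $J^0(C'')=E_1$, the object $D$ embeds in $J^0(\pi/C'')$.
It also embeds in $J^0(\pi/C')$, so it meets $J^0(C)$ trivially.
By Lemma \ref{lemma:peel}, the direct sum of $C$ and an $E_2$-lattice is a subquotient of $I(E)$.
Hence $C\oplus C$ is a subquotient of $I(E)$, and so of a finitely generated subrepresentation of $I(E)$.
\end{proof}

Write $[D]$ for the multiset of composition factors of $D\in\cE$.
For $X$ balanced, let $E_1,\dots,E_m$ be the composition factors of $(X^{U_0})^\natural$, and put
\[
c(X)=\sum_i[E_i],\qquad g(X)=[H^1(U_0,X)^\natural]-\sum_i[J^1(I(E_i))].
\]
We use this only when the subtracted terms are finite.

\begin{lemma}\label{lemma:count}
There are nonzero $A_i\subset I(E_i)$ with $\sum_i[J^0(I(E_i)/A_i)]\geq g(X)$.
\end{lemma}
\begin{proof}
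Let $I=I((X^{U_0})^\natural)$, and let $A\subset I$ be the image of $\ind_K^GX$.
Filter $I$ with graded pieces $I(E_i)$, and let $A_i$ be the graded pieces of the induced filtration on $A$.
They are nonzero because $J^0(A)=J^0(I)$.
By left exactness, $[J^0(I/A)]\leq\sum_i[J^0(I(E_i)/A_i)]$.
Now use the exact sequence $J^0(I/A)\ra J^1(A)\ra J^1(I)$ and Proposition \ref{prop:ind}.
\end{proof}

Fix a minimal nonempty set $\cC$ of exponents such that $E\ra E'$ and $E'\in\cC$ imply $E\in\cC$.
By minimality, there is a path from any member of $\cC$ to any other.
In Lemma \ref{lemma:count}, only the $E_i$ in $\cC$ can contribute members of $\cC$.
The pigeonhole principle and Proposition \ref{prop:branch} give the following criterion.
\begin{equation}\label{eqn:crit}
\text{\emph{If $g(X)$ has more members in $\cC$ than $c(X)$ has, some exponent is wild.}}
\end{equation}

\subsection{Existence}

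Let $X_{\mathrm u}=\Ind_{\ovl U_0K_1}^K1$, which is balanced.
The Bruhat decomposition of $K/K_1$ and Shapiro's lemma give
\begin{equation}\label{eqn:mackey}
H^i(U_0,X_{\mathrm u})=\bigoplus_{w\in W}\Ind_{Z_1}^{Z_0}H^i(U(w)U_1,k).
\end{equation}
Let $R=[k[Z_0/Z_1]^\natural]$, in which every exponent occurs, and let $d_w$ be the dimension of $H^1(U(w)U_1,k)$.
Since $Z_1$ is pro-$p$, we have $c(X_{\mathrm u})=|W|R$ and $[H^1(U_0,X_{\mathrm u})^\natural]=(\sum_wd_w)R$.

\begin{prop}\label{prop:rk1}
If $\bG$ has $F$-rank one and $U$ is neither trivial nor isomorphic to $\Q_p$, then some exponent is wild.
\end{prop}
\begin{proof}
Neither $U_0$ nor $U_1$ is procyclic, so $\sum_wd_w\geq4$.
By Proposition \ref{prop:ps}(2), $g(X_{\mathrm u})\geq4R$, while $c(X_{\mathrm u})=2R$.
Apply (\ref{eqn:crit}).
\end{proof}

\begin{prop}\label{prop:rk2}
If $\bG$ is split, adjoint, and simple of rank two over $\Q_p$, then some exponent is wild.
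\end{prop}
\begin{proof}
Let $\alpha$ and $\beta$ be the simple roots, with $\alpha$ short.
The group $U(w)U_1$ is the product of the root groups $u_\gamma(p^{n_\gamma}\Z_p)$ for $\gamma>0$, where $n_\gamma=0$ if $w\gamma<0$ and $n_\gamma=1$ otherwise.
Call $\gamma$ \emph{free} for $w$ if $in_\delta+jn_\epsilon>n_\gamma$ whenever $\gamma=i\delta+j\epsilon$ with $\delta,\epsilon$ positive roots and $i,j$ positive integers.
Simple roots are free.
By the commutator relations, raising $n_\gamma$ by one for each free $\gamma$ gives a normal subgroup with elementary abelian quotient.
So each free $\gamma$ contributes the character $\gamma^{-1}$ to $H^1(U(w)U_1,k)$.
By Proposition \ref{prop:ps}(3), the term subtracted in $g(X_{\mathrm u})$ is $2|W|R$, which is the contribution of the simple roots.

\medskip
\noindent\emph{Type $G_2$.}
Order the positive roots as $\alpha$, $3\alpha+\beta$, $2\alpha+\beta$, $3\alpha+2\beta$, $\alpha+\beta$, $\beta$.
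The twelve sequences $(n_\gamma)$, and the number of free nonsimple roots for each, are as follows.
\[
\begin{array}{cccccc}
000000&000001&000011&000111&001111&011111\\
0&1&2&1&1&1\\[3pt]
111111&111110&111100&111000&110000&100000\\
4&2&2&3&2&3
\end{array}
\]
So $g(X_{\mathrm u})\geq22R$ and $c(X_{\mathrm u})=12R$, and (\ref{eqn:crit}) applies.

\medskip
\noindent\emph{Type $B_2$.}
The Steinberg representation $\St$ of $\bG(\F_p)$ has $H^i(U_0,\St)=H^i(U_1,k)$.
If $p=2$, there is only one exponent, $g(\St)$ has at least $4-2$ members, and $c(\St)$ has one.
So assume that $p>2$.

Order the positive roots as $\alpha$, $2\alpha+\beta$, $\alpha+\beta$, $\beta$.
Then $\alpha+\beta$ is free for $0001$, $1111$, $1100$, $1000$, and $2\alpha+\beta$ is free for $0011$, $1111$, $1110$, $1000$.
So $g(X_{\mathrm u})\geq8R=c(X_{\mathrm u})$, and we need one more class.

Call an exponent $\chi$ \emph{even} or \emph{odd} according to the sign $\chi(\beta^\vee(-1))$.
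This is $W$-invariant, because $s_\alpha\beta^\vee=\beta^\vee+\alpha^\vee$ and $\alpha^\vee(-1)=1$ in the adjoint group.
Short roots are odd and long roots are even.
Let $X_{\mathrm{ev}}\subset X_{\mathrm u}$ be the sum of the principal series of the even characters.
Every member of $c(X_{\mathrm{ev}})$ is even.
An odd exponent occurs in $g(X_{\mathrm{ev}})$ at least $8+4-8$ times, by the contributions of $\alpha$ and $\alpha+\beta$.
By Lemma \ref{lemma:count}, it receives an arrow from an even exponent.
Hence $\cC$ contains an even exponent.

Let $P=MN$ be the standard parabolic subgroup whose Levi subgroup has the root $\beta$.
Write $X_{\mathrm u}=\Ind_{\ovl P(\F_p)}^{\bG(\F_p)}\rho$, where $\rho$ is the sum of all principal series of $M(\F_p)$, and let $X'$ be the induction of the semisimplification $\rho^{\mathrm{ss}}$.
Then $X'$ is balanced.
Each irreducible constituent of $\rho$ contributes four dimensions to $(X')^{U_0}$, and each principal series of $M(\F_p)$ has length two.
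So $c(X')=c(X_{\mathrm u})$.

Decompose both representations over $\ovl P(\F_p)\backslash\bG(\F_p)/B(\F_p)$.
On each double coset, $X'$ is the associated graded of a filtration on $X_{\mathrm u}$, so its $H^1$ has at least the same composition factors.
The closed double coset is the union of the cells $0000$ and $0001$, where we counted each exponent $5$ times.
There $X'$ is a copy of $\rho^{\mathrm{ss}}$, with $U_0$ acting through $u_\beta(\F_p)$.

Each $\chi$ is the highest weight of exactly two irreducible summands $\tau$ of $\rho^{\mathrm{ss}}$, and $u=u_\beta(1)$ acts on $\tau$ by one Jordan block.
We have an exact sequence
\[
0\ra H^1(u_\beta(\Z_p),\tau)\ra H^1(U_0,\tau)\ra\Hom(N_0,\tau)^{u}\ra0 .
\]
The first term is $\chi^{s_\beta}\beta^{-1}$.
The quotient of $N(\F_p)$ by $u_{2\alpha+\beta}(\F_p)$ is a Jordan block of size two for $u$, generated by $u_\alpha(1)$.
So the last term contains $\ker\big((u-1)^2|_\tau\big)\otimes\alpha^{-1}$.
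This contains $\chi\alpha^{-1}$, and also $\chi(\alpha+\beta)^{-1}$ if $\dim\tau\geq2$.
If $\psi$ is even, then $\chi=\psi(\alpha+\beta)$ is odd, so both $\tau$ with highest weight $\chi$ have dimension at least two.
Thus the closed double coset contributes $\psi$ at least $6$ times.
We conclude that $g(X')\geq c(X')$, with strict inequality at every even exponent, and (\ref{eqn:crit}) applies.

\medskip
\noindent\emph{Type $A_2$.}
Let $\theta=\alpha+\beta$.
Let $A\subset I(1)$ be the image of $\ind_K^G\St$, and let $\pi=I(1)/A$.
The space $H^1(U_1,k)$ has the three factors $\alpha^{-1},\beta^{-1},\theta^{-1}$, and $H^2(U_1,k)$ has dimension $3$ by Poincar\'e duality.
Propositions \ref{prop:ps}(3) and \ref{prop:comm}(3) give
\[
J^0(\pi)=\theta^{-1},\qquad\dim_\cK J^1(\pi)=3-2=1 .
\]
In particular, $1\ra\theta^{-1}$.

We claim that there is a lattice $A'\subset I(\theta^{-1})$ such that the kernel of $J^1(A')\ra J^1(I(\theta^{-1}))$ has $1$ as a factor.
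If $p=2$, take $A'=A$.
If $p>2$, let $Y$ be the dual Weyl module of highest weight $(p-2)\theta$ and $X$ its simple socle.
Then $X^{U_0}=\theta^{-1}$, and $Y/X$ is the trivial module by the Jantzen sum formula \cite[II.8.19--20]{Jantzen}.
A $T(\F_p)$-fixed vector of $Y$ has weight $0$, since no other weight of $Y$ lies in $p-1$ times the root lattice.
If it is also fixed by $U(\F_p)$, then it is killed by all divided powers of positive root vectors, as these move it to distinct weights.
So it is zero, because the algebraic $U$-invariants of $Y$ have weight $(p-2)\theta$.
Hence $Y/X$ embeds in $H^1(U_0,X)$.
Both factors of $J^1(I(\theta^{-1}))$ equal $\theta^{-1}$, which is nontrivial.
So $A'=\ind_K^GX$ proves the claim.

By (\ref{eqn:ker}), we have $\theta^{-1}\ra1$.
By Proposition \ref{prop:comm}(3), $J^1(A')$ has the three factors $1,\theta^{-1},\theta^{-1}$, possibly among others.
Propositions \ref{prop:extract} and \ref{prop:comm}(2) let us embed $A'$ in $\pi$.
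Then $J^0(\pi/A')$ surjects onto the kernel of $J^1(A')\ra J^1(\pi)$, and so it has at least two of these three factors.
By Proposition \ref{prop:branch}, the exponent $1$ is wild.
\end{proof}

\section{The construction}\label{sec:con}

\subsection{Doubling}

\begin{lemma}\label{lemma:double}
Let $C$ be a nonzero finitely generated $G$-representation in which any two nonzero subrepresentations intersect.
Suppose that $C\oplus C$ is a subquotient of $C$.
Then $C$ has a proper quotient $\Pi$ which contains a copy of $C$ and satisfies $\Pi\cong\Pi\oplus\Pi$.
\end{lemma}
\begin{proof}
By iteration, there are a quotient $\varphi:C\ra Q=C/C'$ and an injection $(\iota_0,\dots,\iota_4):C^5\ra Q$.
Necessarily $C'\neq0$.
Let $L$ be the Leavitt algebra \cite{Leavitt}, generated by $x_1,x_2,y_1,y_2$ with relations $y_ix_j=\delta_{ij}$ and $x_1y_1+x_2y_2=1$.
It is nonzero, and $L\cong L^2$ as left $L$-modules.
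Call the four generators $a_1,\dots,a_4$, and put $a_0=0$.
Define $s_i:C\otimes_kL\ra Q\otimes_kL$ by
\[
s_i(c\otimes x)=\iota_i(c)\otimes x-\varphi(c)\otimes a_ix .
\]
The map $(s_0,\dots,s_4)$ on $(C\otimes L)^5$ agrees with $(\iota_i\otimes1)_i$ on $(C'\otimes L)^5$.
This subrepresentation is essential, since $C'$ is essential in $C$.
So $(s_0,\dots,s_4)$ is injective.

Let $\Pi$ be the cokernel of $(s_1,\dots,s_4)$.
It contains $C$ via $s_0$.
It is a right $L$-module, so $\Pi\cong\Pi\otimes_LL\cong\Pi\oplus\Pi$.
Finally, the image of $Q\otimes a_ix$ in $\Pi$ lies in that of $Q\otimes x$.
Hence $Q\otimes1$ surjects onto $\Pi$.
\end{proof}

Over any field, if $\Pi$ is finitely generated and $\Pi\cong\Pi\oplus\Pi$, then \emph{no nonzero quotient $\pi$ of $\Pi$ is admissible}.
Indeed, $\Hom_G(\Pi,\pi)$ is nonzero and isomorphic to its own square, so it is infinite-dimensional.
It embeds in a finite power of $\pi^{K'}$, for any open subgroup $K'$ fixing a finite set of generators of $\Pi$.

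The next result is needed only for Theorem \ref{thm:abs}.

\begin{prop}\label{prop:abs}
Let $C$ be as in Lemma \ref{lemma:double}, with an endomorphism $t$ making it a torsion-free $k[t]$-module.
Assume the following.
\begin{enumerate}
\item Every nonzero subrepresentation contains $hC$ for some nonzero $h\in k[t]$.
\item There is a finite extension $D$ of $k(t)$ in which $k$ is algebraically closed, and a ring homomorphism $j:\End_G(C)\ra D$ which is the identity on $k[t]$ and does not vanish on injective maps.
\end{enumerate}
Then $\Pi$ has a nonzero absolutely irreducible quotient.
\end{prop}
\begin{proof}
Call a representation \emph{large} if it has $C$ as a subquotient, and \emph{small} otherwise.
By (1), the small representations form a Serre subcategory, and $C$ has no nonzero small subrepresentation.
Let $\cA$ be the quotient category.
Let $Q$ be a large quotient of $\Pi$.

\emph{Step 1: if $A\subset Q$ is large, then $A$ surjects onto some large quotient of $Q$.}
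Passing to a quotient, we may assume that there is an injection $(\iota_0,\iota_1):C^2\ra A$.
Let $\varphi:C\ra Q$ be the projection, whose kernel is nonzero.
As in Lemma \ref{lemma:double}, $(\iota_0,\iota_1-\varphi)$ is injective.
So the cokernel of $\iota_1-\varphi$ is large, and $\iota_1(C)$ surjects onto it.

\emph{Step 2: for $v,w\in Q$, there is a large quotient in which either $w\in kv$ or $\Ann(v)w$ is everything.}
Here $\Ann(v)\subset k[G]$ is the annihilator in that quotient.
By Step 1, we may assume that $\Ann(v)w$ is small in every quotient of $Q$.
Then $w$ generates a small subrepresentation modulo $k[G]v$.
If $k[G]v$ is small, we divide by the subrepresentation generated by $v$ and $w$.
Otherwise we may assume that $v$ generates $Q$ and that $Q\supset C\oplus C$.

The rule $av\mapsto aw$ now defines an endomorphism $e$ of $Q$ in $\cA$.
By our assumption it preserves every subobject, so it acts on every subquotient.
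On $C\oplus C$ it preserves both summands and all graphs.
So it acts on both summands by the same central element $d$ of $\End_\cA(C)$.

Let $O\subset\End_\cA(C)$ be the commutative ring generated by $k[t]$ and $d$.
For $y\in O$, (1) gives a nonzero $h\in k[t]$ with $yh\in\End_G(C)$.
Then $y\mapsto j(yh)/h$ is a ring homomorphism $O\ra D$.
If $j(yh)=0$, then $yh$ kills some $h'C$ with $h'\neq0$, so $hh'y=0$ and $y=0$.
Thus $O\subset D$.

Choose $h\neq0$ such that $C/hC$ has a subquotient $C'\cong C$.
As $O$ is torsion-free of finite rank over $k[t]$, the ring $O/hO$ is finite-dimensional over $k$.
So $f(d)\in hO$ for some nonzero polynomial $f$ over $k$.
Then $f(e)$ kills $C'$, viewed as a subquotient of the second summand.
The graph argument applied to $C\oplus C'$ shows that $e$ acts on $C'$ by $d$.
So $f(d)=0$, and $d\in k$.
By Step 1, pass to a large quotient onto which the first summand surjects.
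There $e=d$, so $w-dv$ generates a small subrepresentation, by which we divide.

\emph{Step 3.}
The set $\Pi$ is countable.
Apply Step 2 to all pairs $(v,w)$ in turn, and let $\pi$ be the colimit of the resulting quotients.
It is nonzero because $\Pi$ is finitely generated.
For all $v,w\in\pi$, either $w\in kv$ or $\Ann(v)w=\pi$.
Taking $v=0$ shows that $\pi$ is irreducible.
Taking $w=e(v)$ for an endomorphism $e$ shows that $\End_G(\pi)=k$.
By the density theorem, $\pi$ is absolutely irreducible.
\end{proof}

\subsection{General groups}

For a standard parabolic subgroup $P=MN$, let $A_M$ be the maximal split central torus of $M$.

\begin{lemma}\label{lemma:fg}
Let $\tau$ be an $M$-representation generated by vectors $v_i$, on which $A_M$ acts by a character.
Then $\Ind_{\ovl P}^G\tau$ is generated by the functions supported on $\ovl PN_0$ with constant value $v_i$ on $N_0$.
\end{lemma}
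\begin{proof}
The translates of these functions under $A_M$ and $N$ span the spaces $C_c^\infty(N)\otimes v_i$.
Translating by $M$ gives all functions supported on $\ovl PN$, and these generate.
\end{proof}

\begin{lemma}\label{lemma:levi}
Let $\bH$ be an isotropic $F$-simple factor of $\bG^{\ad}$.
Unless $F=\Q_p$ and $\bH$ is split, there is a standard Levi subgroup $M$ such that $M/A_M$ satisfies the hypotheses of Proposition \ref{prop:rk1}.
If $F=\Q_p$ and $\bH$ is split and not $\PGL_2$, there is one whose adjoint group has a split simple factor of rank two.
\end{lemma}
\begin{proof}
Consider the Levi subgroups attached to single simple roots of $\bH$.
One of them is as required unless $F=\Q_p$ and all relative root spaces of $\bH$ are lines.
In that case the centralizer of a maximal split torus of $\bH$ acts faithfully on these lines, so it is a split torus and $\bH$ is split.
For the last claim, take two adjacent simple roots.
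\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{thm:main}]
Take $M$ as in Lemma \ref{lemma:levi}, and let $H$ be $M/A_M$ or the group of points of the rank two factor.
By Propositions \ref{prop:rk1} and \ref{prop:rk2}, $H$ has a wild exponent over $\F_p$.
Proposition \ref{prop:comm}(2) and Lemma \ref{lemma:double} give a nonzero finitely generated $H$-representation $\Pi$ over $\F_p$ with $\Pi\cong\Pi\oplus\Pi$.

The image of $M$ in $H$ is cocompact by the Iwasawa decomposition, since it contains the group $U$ of $H$ and a finite index subgroup of its $\Lambda$.
So $\Pi$ is finitely generated over $M$, and $A_M$ acts trivially.
By Lemma \ref{lemma:fg}, $(\Ind_{\ovl P}^G\Pi)\otimes_{\F_p}k$ is finitely generated.
It is nonzero and isomorphic to its own square.
It therefore has an irreducible quotient, and this quotient is not admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abs}]
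Take $M$ as in the first case of Lemma \ref{lemma:levi}, and put $\ovl M=M/A_M$.
Choose $k$ so that the irreducible representations of $K$, and of the group $Z_0$ of $\ovl M$, are absolutely irreducible.
Let $E=V^\natural$ be a wild exponent of $\ovl M$, and let $C=C_e$.
For $\ovl M$ we have $k[\Lambda^+]=k[t]$ and $Z/Z_0\cong\Z$.
So the endomorphisms of $\ind_{Z_0}^ZV$ form a Laurent polynomial ring in one variable, and $D=\End(E)$ is its fraction field.
Thus $C$ satisfies the hypotheses of Proposition \ref{prop:abs}, with $j=J^0$.
This finishes the proof if $M=G$.
For $\GL_2(F)$, the residue field is a valid choice of $k$.

In general, we claim that after enlarging $k$ there is an unramified character $\eta$ of $M$ such that every nonzero subrepresentation of $I(E\otimes\eta)$ contains a nonzero $f_{e'}$.
As a $K$-representation, $I(E\otimes\eta)$ does not depend on $\eta$.
Its $U_0K_1$-invariants have finite dimension $m$ over $k(t)$, and the Hecke action of $\lambda_0$ on them is regular in $\eta$.
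For each irreducible $K$-representation $\sigma$, consider the $k(t)$-linear map
\[
\Hom_K(\sigma,I(E\otimes\eta))\ra\Hom_k(\sigma^{U_0},I(E\otimes\eta)^{U_0K_1}),\qquad\phi\mapsto\lambda_0^m\cdot\phi .
\]
At the generic point of the torus of unramified characters, $E\otimes\eta$ is an object of the category $\cE$ for $G$.
There a nonzero $\phi$ factors through $I$ applied to a nonzero map $(\sigma^{U_0})^\natural\ra E\otimes\eta$.
By Proposition \ref{prop:embed}, it is nonzero on $J^0$.
So the displayed maps are generically injective.
As there are finitely many $\sigma$, they are all injective for some $\eta$ over a finite field.
A vector not killed by $\lambda_0^m$ is killed by no power of $\lambda_0$, so the claim follows from Proposition \ref{prop:ps}(1).

By Lemma \ref{lemma:fg}, $f_{e'}$ generates $\Ind_{\ovl P}^G(C_{e'}\otimes\eta)$.
Hence the finitely generated representation $\Ind_{\ovl P}^G(C\otimes\eta)$ satisfies condition (1) of Proposition \ref{prop:abs}.
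It inherits the other hypotheses from $C$, because parabolic induction is exact and, in characteristic $p$, fully faithful \cite[Theorem 5.3]{V2}.
Now apply Proposition \ref{prop:abs} and the observation after Lemma \ref{lemma:double}.
\end{proof}

\section{The remaining groups}\label{sec:conv}

In this section, $k$ is any field of characteristic $p$.
Let $G'=\GL_2(\Q_p)$ and $K'=\GL_2(\Z_p)$.
Let $\sigma$ be an irreducible $K'$-representation, $\Sigma=\ind_{K'}^{G'}\sigma$, and $\cH=\End_{G'}(\Sigma)$.
We recall the following from \cite{BL,Br03}.
\begin{itemize}
\item We have $\cH=k[z^{\pm1},T]$, where $z$ is the action of the central element $p$, and $\Sigma$ is free over $\cH$.
\item For any field $k_1$ over $k[z^{\pm1}]$, every nonzero subrepresentation of $\Sigma\otimes_{k[z^{\pm1}]}k_1$ contains a copy of $\sigma$.
\item For any field $\kappa$ over $\cH$, the representation $\Sigma\otimes_\cH\kappa$ is admissible over $\kappa$.
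Either it is absolutely irreducible, or its two factors are twists of the trivial and Steinberg representations by a character with values in the image of $\cH$.
On every weight of each factor, the operator $T$ acts by its image in $\kappa$.
\end{itemize}
The following extends the theorem of \cite{Berger} to products.

\begin{prop}\label{prop:conv}
Let $R$ be a finitely generated commutative $k$-algebra, and let $\Gamma$ be a compact group with an open pro-$p$ subgroup.
Every simple smooth $R[(G')^r\times\Gamma]$-module $\pi$ is admissible over $k$.
\end{prop}
\begin{proof}
If $r=0$, an open normal pro-$p$ subgroup acts trivially, and $\pi$ is finite-dimensional by the Nullstellensatz.
If $r>0$, write the group as $G'\times G''$, and choose $\sigma$ with $V=\Hom_{K'}(\sigma,\pi)\neq0$.
The element $z$ generates a subfield $k_1$ of the center of $\End(\pi)$, and $V$ is a $k_1[T]$-module.
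We claim that
\[
\pi\cong\tau_0\otimes_{\cH'}V',
\]
where $\cH'$ is a domain which is a quotient of $\cH$, $\tau_0$ is a nonzero $\cH'$-free subquotient of $\Sigma\otimes_\cH\cH'$ or a twist of the trivial or Steinberg representation over $\cH'$, and $V'$ is a smooth $(R\otimes\cH')[G'']$-module which is torsion-free over $\cH'$.

Suppose that $V$ is torsion-free over $k_1[T]$.
Then $\Sigma\otimes_\cH V$ is a union of finite direct sums of copies of $\Sigma\otimes_{k[z^{\pm1}]}k_1$.
Every nonzero $k_1[G']$-submodule thus contains a copy of $\sigma$, which is of the form $\sigma\otimes v$ with $0\neq v\in V$.
So the surjection $\Sigma\otimes_\cH V\ra\pi$ is injective.
We take $\cH'$ to be the image of $\cH$ in $k_1[T]$, $\tau_0=\Sigma\otimes_\cH\cH'$, and $V'=V$.

Otherwise $\pi$ contains a factor $\tau$ of $\Sigma\otimes_\cH\kappa$ for some residue field $\kappa$ of $k_1[T]$.
Since $T$ generates $\kappa$ over $k_1$, the third fact above shows that $\tau$ is irreducible over $k_1$, with endomorphism ring $\kappa$.
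So $\pi\cong\tau\otimes_\kappa\Hom_{k_1[G']}(\tau,\pi)$.
We take $\cH'$ to be the image of $\cH$ in $\kappa$, and $\tau_0$ the evident model of $\tau$ over $\cH'$.
This proves the claim.

As $\tau_0$ is free and $\pi$ is simple, $V'$ is simple.
By induction, it is admissible over $k$.
Then $\cH'$ acts faithfully on a finite-dimensional space of invariants in $V'$, so it is a finite field extension of $k$.
Hence $\tau_0$ is admissible over $k$, and so is $\pi$.
\end{proof}

We now complete the proof of Theorem \ref{thm:main}.
Suppose that $\bG^{\ad}$ has exactly $r$ isotropic simple factors, each of them $\PGL_2$ over $\Q_p$.
By Clifford theory, the property that all irreducible representations are admissible passes in both directions between a group and an open normal subgroup of finite index.
It also passes to quotients.
The group $G$ has an open normal subgroup of finite index which is a quotient of $\SL_2(\Q_p)^r\times\Z^s\times\Gamma$, with $\Gamma$ as in Proposition \ref{prop:conv}.
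For $r=0$ this subgroup is $\Lambda K$, and for $r>0$ it is the image of the product of the connected center and the simply connected cover.
Moreover, $\SL_2(\Q_p)\times p^\Z(1+p^2\Z_p)$ is open and normal of finite index in $\GL_2(\Q_p)$.
So Proposition \ref{prop:conv} with $R=k[\Z^s]$ shows that every irreducible $G$-representation over $k$ is admissible.

\end{document}
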